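\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{construction}{Construction}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}_M^L}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\clin}{c_{\mathrm{lin}}}

\begin{document}

\title{Optimal Coding over Sets for Two Erroneous Sequences,\\ and Caps of Nearly Full Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study codes for DNA storage whose codewords are unordered sets of $M$ sequences of length $L$. When a fixed number of sequences is corrupted, the known general bounds on the redundancy differ by a factor of two or more. We show that two sequences, each with any fixed number of substitutions, insertions and deletions, can be corrected with redundancy $(2+o(1))\log M$, for every $M=2^{\beta L}$ with $0<\beta<1$. This meets the sphere-packing bound. For deletions alone we determine the leading term for up to four erroneous sequences. The main tool superimposes many checks at the price of one. It also advances the classical problem of nonbinary codes of fixed distance, which coding over sets contains. For every $\eta>0$ and a set of primes $p$ of positive density, we construct subsets of $\F_p^m$ of size $p^{(1-\eta)m}$ with no three points on a line. The exponent previously known for large fields tends to $2/3$. Consequently, linear codes of distance four and five come arbitrarily close to the Hamming exponent, and distance six is attainable over every alphabet with redundancy coefficient $5/2$ instead of $3$.
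\end{abstract}

\section{Introduction}

Synthetic DNA is a candidate medium for archival storage because it is dense and durable. A synthesizer writes the data on many short strands, a container holds them, and a sequencer reads them back. Experiments have shown that this works in practice \cite{CGK12,Gol13} and that error-correcting codes are an essential part of it \cite{Gra15}.

Two features set this medium apart. The strands come back in no particular order, and they suffer insertions and deletions as well as substitutions. Lenz, Siegel, Wachter-Zeh and Yaakobi \cite{LSWY18} captured both by taking codewords to be sets, and asked how much redundancy is then needed. Writing an index on every strand already costs a number of bits linear in the number $M$ of strands. For a fixed number of errors the right order is at most logarithmic in $M$ \cite{LSWY20,SRB21,WS22}, but the general upper and lower bounds have different leading terms.

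The goal of this work is to find the leading term. We show that the question contains the old problem of $q$-ary codes of fixed distance $d$. That problem is solved for all $q$ only when $d\le5$, the cases $d=4,5$ being a recent theorem of Yekhanin \cite{Yek26}. We settle the question for sets, without losses of sequences, at all of these distances. With the same tool we then make progress on the classical problem itself, for caps, for linear codes and for distance six.

\section{DNA Channel Model and Results}\label{sec:model}

We use the model of \cite{LSWY18}. Data is stored as a member of
\[
\cX=\{\cS\subseteq\{0,1\}^L:|\cS|=M\}.
\]
Throughout, $M=\lfloor2^{\beta L}\rfloor$ and $L\to\infty$, while $0<\beta<1$ and the positive integers $t,\epsilon$ are fixed. Logarithms are binary unless a base is shown.

The channel replaces at most $t$ sequences of $\cS$ by words obtained from them through at most $\epsilon$ errors each. It outputs the resulting set, so equal words merge. The error type $\mathsf T$ is one of $\mathcal H$ (substitutions), $\mathcal L$ (insertions and deletions), $\mathcal D$ (deletions) and $\mathcal E$ (all three, called \emph{edits}).

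\begin{defn}
Two sets are \emph{confusable} if they have a common output. A code $\cC\subseteq\cX$ is a \textbf{$(0,t,\epsilon)_{\mathsf T}$ error-correcting code} if no two distinct members are confusable. Its \emph{redundancy} is $r(\cC)=\log|\cX|-\log|\cC|$.
\end{defn}

The leading $0$ says, as in \cite{LSWY18}, that no sequence is lost. Erroneous sequences that are recognizable by their length behave like erasures. We therefore put
\begin{equation}\label{eq:w}
w=\begin{cases}t,&\text{if }\mathsf T=\mathcal D,\text{ or }\mathsf T=\mathcal L\text{ and }\epsilon=1,\\ 2t,&\text{otherwise.}\end{cases}
\end{equation}

\begin{defn}
Let $A_q(n,d)$ be the largest size of a $q$-ary code of length $n$ and Hamming distance $d$. The \emph{redundancy coefficient} is
\[
c(q,d)=\liminf_{n\to\infty}\frac{n-\log_qA_q(n,d)}{\log_qn},
\]
and $\clin(q,d)$ is the same quantity for linear codes. A \emph{cap} is a subset of $\F_q^m$ with no three points on an affine line.
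\end{defn}

We collect the closest earlier results in a remark.

\begin{remark}\normalfont
\begin{enumerate}
\item Up to lower-order terms, the optimal redundancy lies between $t\log M$ and $2t\log M$ for type $\mathcal H$ \cite{LSWY20}. For type $\mathcal D$ it lies between $\lfloor t/2\rfloor\log M$ \cite{WS22} and $t\log M$ \cite{LSWY20}, and it is $O(\log L)$ when $t=1$. See \cite[Table I]{WS22}.
\item The Hamming bound gives $c(q,d)\ge\lfloor(d-1)/2\rfloor$. Dumer \cite{Dum95} proved $\clin(q,5)\le7/3$ and $\clin(q,6)\le3$. Yekhanin and Dumer \cite{YD04} proved $\clin(q,d)\le d-3+1/(d-2)$ in characteristic above $d-3$. Yekhanin \cite{Yek26} obtained $c(q,d)\le d-3$ for fixed $q$ and $d\ge4$ with nonlinear codes. That result does not apply to sets: a sequence has $L^{\Theta(\epsilon)}$ error patterns, and it has no position that survives an error.
\item Caps give linear codes of distance four. Edel and Bierbrauer \cite{EB99} constructed caps of size about $(q^4+q^2-1)^{m/6}$, whose exponent tends to $2/3$ as $q$ grows. Better bounds are known for some small fields, see e.g.\ \cite{EL23}. To our knowledge, no exponent above $3/4$ was known for any $q\ge3$. For each fixed odd prime the exponent is less than $1$ \cite{EG17}.
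\end{enumerate}
\end{remark}

Our results are the following two theorems. Table~\ref{tab:results} compares them with the earlier bounds.

\begin{thm}\label{thm:sets}
If $w\le4$, then the least redundancy of a $(0,t,\epsilon)_{\mathsf T}$ error-correcting code in $\cX$ is
\[
\big(\lfloor w/2\rfloor+o(1)\big)\log M .
\]
\end{thm}

\begin{thm}\label{thm:caps}
For every $0<\eta<1$ there is a set of primes of positive density such that, for each $p$ in it and all large $m$, the space $\F_p^m$ contains a cap of size at least $p^{(1-\eta)m}$. For these primes,
\[
\clin(p,6)\le\frac{5}{2(1-\eta)}\qquad\text{and}\qquad\clin(p,d)\le\frac{d-3}{1-\eta}\quad(4\le d\le p+2).
\]
Moreover, $c(q,6)\le5/2$ for every integer $q\ge2$.
\end{thm}

\begin{table}[h]
\caption{Leading coefficients of the redundancy. For linear codes, limits over large prime fields are shown; in the last column the primes are those of Theorem~\ref{thm:caps}, with $\eta\to0$.}
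\label{tab:results}
\centering
\begin{tabular}{l|c|c|c}
Error correction & Lower bound & Earlier general upper bound & This paper\\\hline
$(0,1,\epsilon)_{\mathcal H}$ & $1$ & $2$ & $1$\\
$(0,2,\epsilon)_{\mathcal H}$ & $2$ & $4$ & $2$\\
$(0,t,\epsilon)_{\mathcal D}$, $t=2,3,4$ & $1,\,1,\,2$ & $2,\,3,\,4$ & $1,\,1,\,2$\\\hline
linear, $d=4$ & $1$ & $3/2$ & $1$\\
linear, $d=5$ & $2$ & $7/3$ & $2$\\
every alphabet, $d=6$ & $2$ & $3$ & $5/2$
\end{tabular}
\end{table}

Theorem~\ref{thm:sets} leaves open losses of sequences and the case $w\ge5$. Section~\ref{sec:bounds} shows that the same formula for a larger $w$ and all $\epsilon$ would determine $c(q,w+1)$ for all $q$. Our codes over sets can be decoded in time polynomial in $M$, but they rest on random choices and we give no efficient encoder.

\section{Code Constructions}\label{sec:const}

\subsection{Superposition of Checks}

Suppose that there are $R$ kinds of errors, each detected by its own check. Storing all the checks multiplies the redundancy by $R$. Instead, we arrange the data in a large square array of blocks, apply every check blockwise, and add the $R$ resulting arrays after shifting them by different small amounts.

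We write arrays as polynomials, with $z^j=z_1^{j_1}z_2^{j_2}$ for $j\in\Z^2$. The coefficient of $z^j$ in $\sigma$ is $\sigma(j)$. The shifts are $v_r=(r,r^2)$.

\begin{lemma}\label{lem:super}
Let $\sigma_1,\dots,\sigma_R$ be polynomials in $z_1,z_2$ with coefficients in an abelian group. Suppose that for some $r$ the support of $\sigma_r$ is nonempty and contains the supports of all the others. Then $\sum_{i=1}^Rz^{v_i}\sigma_i\ne0$.
\end{lemma}

\begin{proof}
The linear form $\Lambda(j)=2rj_1-j_2$ satisfies $\Lambda(v_r)-\Lambda(v_i)=(r-i)^2$. Let $j$ maximize $\Lambda$ on the support of $\sigma_r$. The coefficient of $z^{j+v_r}$ in the sum is $\sum_i\sigma_i(j+v_r-v_i)$. For $i\ne r$ we have $\Lambda(j+v_r-v_i)>\Lambda(j)$, so that term vanishes. The coefficient is therefore $\sigma_r(j)\ne0$.
\end{proof}

The proof is the usual vertex argument for Newton polygons. Its use here is in the spirit of the theorem of Gargano, K\"orner and Vaccaro \cite{GKV94}, by which a finite family of zero-error constraints can asymptotically be met at the cost of the hardest one.

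\subsection{A Construction for Clustered Differences}\label{sec:cluster}

We first treat sets of words of a length $N$, which will later be about $\log M$. In this subsection $N$ is large and $P=\lceil\log^7N\rceil$.

\begin{defn}
A \emph{$w$-pattern} is a nonzero function $\mu:\{0,1\}^N\to\{0,\pm1\}$ whose support has at most $P$ elements and lies in a union of $w$ Hamming balls of radius $P$.
\end{defn}

We seek an additive check of about $\lfloor w/2\rfloor N$ bits that vanishes on no $w$-pattern. We combine a parabola with Behrend's sphere \cite{Beh46}, as Ruzsa did for a single equation in four variables \cite{Ruz93}; see also \cite{CT14,Yek26}. Here the number of equations grows with $N$ and each variable is a cluster of words. Polynomial weights and Lemma~\ref{lem:super} handle both difficulties. There are four ingredients.

\emph{Spheres.} Let $n=\lceil\log^2N\rceil$ and $K=\lceil N^{1/4}\rceil$. The squared norm takes at most $n4^n$ values on $\{0,\dots,2^n-1\}^n$. Hence some sphere around the origin contains at least $2^{n(n-3)}$ of these points. Fix an injection from blocks of $n(n-3)$ bits to these points. A \emph{lane} is a $K\times K$ array of blocks. Pad $u\in\{0,1\}^N$ with zeros to the least possible number $g$ of lanes, so that $gK^2n^2=(1+o(1))N$. Replacing each block by its point gives an integer vector $a(u)$. We also read $a(u)$ as a vector of $gn$ polynomials in $\Z[z_1,z_2]$: within a lane, the coefficient of $z^j$ is the point of block $j\in\{0,\dots,K-1\}^2$.

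\emph{Colors.} Let $\chi$ be a Reed--Solomon syndrome with $4Pn$ check symbols over a prime field of order between $2^{n+1}$ and $2^{n+2}$, applied to integer vectors of the length of $a(u)$. It is additive, and
\begin{equation}\label{eq:chi}
\chi(b)\ne0\quad\text{if $b\ne0$ has at most $4Pn$ nonzero entries, all of absolute value less than $2^{n+1}$.}
\end{equation}
The \emph{color} of $u$ is $\gamma(u)=\chi(a(u))$. It has $\log^{O(1)}N$ bits. Let $\psi(u)$ be a Reed--Solomon syndrome of $u$ with $P^2$ check symbols, where each lane is one symbol. It separates words that differ in at most $P^2$ lanes and has $N^{1/2+o(1)}$ bits. Encode the pair $(\gamma(u),\psi(u))$ injectively as an element $f(u)$ of a prime field of order $p_0>P$, with $\log p_0=N^{1/2+o(1)}$.

\emph{Weights.} We choose functions $\omega_1,\dots,\omega_R$ from the colors to $\{-P,\dots,P\}$ with the following property.
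\begin{itemize}
\item[(W)] Every function from a set of at most $P$ colors to $\{-P,\dots,P\}$ that has at most four nonzero values is the restriction of some $\omega_r$.
\end{itemize}
This is possible with $R=\log^{O(1)}N$. Indeed, let each value of each $\omega_r$ independently be $0$ with probability $1-1/P$, and uniform otherwise. One $\omega_r$ meets a given requirement with probability $P^{-O(1)}$, and there are $2^{\log^{O(1)}N}$ requirements, so a union bound applies. For a color $\gamma$ and an integer vector $\nu$ indexed by the colors, put
\[
\lambda_\gamma=\sum_{r=1}^R\omega_r(\gamma)z^{v_r},\qquad
\lambda(\nu)=\sum_\gamma\nu(\gamma)\lambda_\gamma=\sum_{r=1}^R\langle\nu,\omega_r\rangle z^{v_r}.
\]

\emph{Evaluation.} Let $K'=K+2R^2$ and $X=2^nN$. Let $p_1$ be a prime between $X^{gnK'^2}$ and $2X^{gnK'^2}$, so that $\log p_1=(1+o(1))N$. For a polynomial $\lambda$ and a vector $b=(b_0,\dots,b_{gn-1})$ of polynomials, define in $\F_{p_1}$
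\[
\overline\lambda=\lambda(X,X^{K'}),\qquad\overline b=\sum_i\overline{b_i}\,X^{iK'^2}.
\]
These maps are additive and satisfy $\overline{\lambda b}=\overline\lambda\,\overline b$. Call $b$ \emph{small} if its degree in each variable is less than $K'$ and its coefficients have absolute value less than $X$. The coefficients of a small vector act as signed digits in base $X$ of an integer of absolute value less than $p_1$. Hence
\begin{equation}\label{eq:small}
\text{a small vector $b$ with $\overline b=0$ is zero.}
\end{equation}

\begin{construction}\label{con:cluster}
For $u\in\{0,1\}^N$ let
\[
h_0(u)=\big(1,f(u),\dots,f(u)^{P-1}\big),\qquad
h_1(u)=\overline{\lambda_{\gamma(u)}}\cdot\overline{a(u)},\qquad
h_2(u)=\overline{\lambda_{\gamma(u)}}\cdot\overline{a(u)}^{\,2}.
\]
For $w\le4$ let $h=(h_0,\dots,h_{\lfloor w/2\rfloor})$, with values in the group $G=\F_{p_0}^P\times\F_{p_1}^{\lfloor w/2\rfloor}$.
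\end{construction}

\begin{lemma}\label{lem:cluster}
For $w\le4$ and large $N$, every $w$-pattern $\mu$ satisfies $\sum_u\mu(u)h(u)\ne0$.
\end{lemma}

\begin{proof}
Suppose that the sum vanishes.

\emph{Step 1: clusters.} Partition the support of $\mu$ into $m\le w$ nonempty clusters, each inside one of the balls. Two words of a cluster differ in at most $2P$ blocks, so by \eqref{eq:chi} they have different colors. Let $u_{i\gamma}$ be the word of color $\gamma$ in cluster $i$. Put $\nu_i(\gamma)=\mu(u_{i\gamma})$, or $\nu_i(\gamma)=0$ if there is no such word. Each $\nu_i$ is a nonzero vector with entries in $\{0,\pm1\}$.

By the check $h_0$ and the Vandermonde determinant, $\mu$ sums to zero on every fiber of $f$. This holds over $\Z$ because $p_0>P$. In particular,
\begin{equation}\label{eq:sumzero}
\nu_1+\dots+\nu_m=0,
\end{equation}
so $m\ge2$. This settles $w=1$.

Call a lane \emph{good} if in this lane every word of the support agrees with the center of its ball. At most $P^2$ lanes are not good. For all $u$ in cluster $i$, the vector $a(u)$ has the same restriction $a_i$ to the good lanes. We have that
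\begin{equation}\label{eq:notall}
a_1,\dots,a_m\text{ are not all equal,}
\end{equation}
since otherwise $\psi$, and hence $f$, would be injective on the support of $\mu$.

The vector $\sum_u\mu(u)\lambda_{\gamma(u)}a(u)$ is small. By the check $h_1$ and \eqref{eq:small},
\begin{equation}\label{eq:linear}
\sum_u\mu(u)\lambda_{\gamma(u)}a(u)=0,\qquad\text{and on the good lanes}\qquad\sum_{i=1}^m\lambda(\nu_i)a_i=0.
\end{equation}

\emph{Step 2: convexity.} Let $I$ be a set of clusters. For $i\in I$ let $\xi_i$ be a combination of $\nu_1,\dots,\nu_m$ with coefficients in $\{0,\pm1,\pm2\}$. Assume that
\[
\sum_{i\in I}\xi_i=0,\qquad\sum_{i\in I}\lambda(\xi_i)a_i=0,
\]
and that some real vector $\omega$ has $\langle\xi_i,\omega\rangle>0$ for all $i\in I$ but one. We claim that the $a_i$ with $i\in I$ are equal.

The vector $(\langle\nu_i,\omega\rangle)_{i\le m}$ is a linear combination of the columns $(\nu_i(\gamma))_{i\le m}\in\{0,\pm1\}^m$. So we may assume that $\omega$ is supported on at most four of the colors that occur in $\mu$. The inequalities then form one of finitely many strict homogeneous systems in at most four unknowns. They therefore have an integer solution bounded by an absolute constant. By (W), we may take $\omega=\omega_r$ for some $r$.

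Fix a good lane. In it, put $\sigma_{r'}=\sum_{i\in I}\langle\xi_i,\omega_{r'}\rangle a_i$ for $1\le r'\le R$, so that $\sum_{r'}z^{v_{r'}}\sigma_{r'}=0$. At a block where the $a_i$ agree, every $\sigma_{r'}$ vanishes because $\sum\xi_i=0$. At a block where they do not all agree, $\sigma_r$ is nonzero. Otherwise one point of a sphere would be a convex combination, with positive coefficients, of points of that sphere not all equal to it. By Lemma~\ref{lem:super} there is no block of the second kind. This proves the claim.

\emph{Step 3: unpaired clusters.} If $m\le3$, choose $\omega$ with all $\langle\nu_i,\omega\rangle\ne0$. By \eqref{eq:sumzero}, exactly one of these numbers is negative for $\omega$ or for $-\omega$. Step 2 and \eqref{eq:linear} then contradict \eqref{eq:notall}. This settles $w\le3$.

Let $m=4$, and suppose that some $\nu_i$ is proportional to none of the other three. Choose $\omega$ orthogonal to $\nu_i$ and to none of the others. Perturb it slightly to either side of that hyperplane. On one side an odd number of the four inner products is negative. After changing the sign of $\omega$ if necessary, exactly one is negative. This gives the same contradiction.

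So each $\nu_i$ is proportional to another one, and hence equal to it up to sign. Either all four agree up to sign, or they form two pairs that span different lines. In both cases \eqref{eq:sumzero} lets us number the clusters so that $\nu_2=-\nu_1$ and $\nu_4=-\nu_3$. If all four agree up to sign, we also arrange that $\nu_3=-\nu_1$.

\emph{Step 4: paired clusters.} If two clusters $i\ne i'$ contain the same colors, then $a(u_{i\gamma})-a(u_{i'\gamma})$ does not depend on $\gamma$. Indeed, the difference of its values at two colors has at most $4Pn$ nonzero entries and is annihilated by $\chi$, so it vanishes by \eqref{eq:chi}. The common value is nonzero because the clusters are disjoint. Put
\begin{align*}
D&=a(u_{1\gamma})-a(u_{2\gamma}),&\lambda&=\lambda(\nu_1),&B&=\sum_\gamma\nu_1(\gamma)\lambda_\gamma a(u_{1\gamma}),\\
D'&=a(u_{3\gamma})-a(u_{4\gamma}),&\lambda'&=\lambda(\nu_3),&B'&=\sum_\gamma\nu_3(\gamma)\lambda_\gamma a(u_{3\gamma}).
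\end{align*}
The polynomials $\lambda,\lambda'$ are nonzero by (W). Equation \eqref{eq:linear} and the check $h_2$ read
\[
\lambda D+\lambda'D'=0,\qquad
\overline D\cdot\overline{2B-\lambda D}+\overline{D'}\cdot\overline{2B'-\lambda'D'}=0.
\]
Multiply the second equation by $\overline\lambda\,\overline{\lambda'}$. Then divide by $\overline{\lambda D}=-\overline{\lambda'D'}$, which is nonzero by \eqref{eq:small}. This shows that the two sides of
\begin{equation}\label{eq:mid}
\lambda'(2B-\lambda D)=\lambda(2B'-\lambda'D')
\end{equation}
have the same evaluation. Their difference has degree less than $K'$ in each variable and coefficients of absolute value at most $6R^2P^42^n<X$. So \eqref{eq:mid} holds exactly.

Suppose that $\nu_3=-\nu_1$. Then $\lambda'=-\lambda$ and $D'=D$. Also $B'=-B+\lambda D''$, where $D''=a(u_{1\gamma})-a(u_{3\gamma})\ne0$. Equation \eqref{eq:mid} becomes $2\lambda^2D''=0$, a contradiction.

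Otherwise $\nu_1$ and $\nu_3$ are linearly independent. On the good lanes, \eqref{eq:mid} says $\lambda\lambda'(a_1+a_2)=\lambda\lambda'(a_3+a_4)$. Hence $a_4=a_1+a_2-a_3$. Substituting in \eqref{eq:linear} gives
\[
\lambda(\nu_3-\nu_1)\,a_1+\lambda(\nu_3+\nu_1)\,a_2+\lambda(-2\nu_3)\,a_3=0.
\]
By independence, some $\omega$ has positive inner product with both $\nu_3-\nu_1$ and $\nu_3+\nu_1$. Step 2 yields $a_1=a_2=a_3$, and then $a_4$ equals them too. This contradicts \eqref{eq:notall}.
\end{proof}

The size of the check in Construction~\ref{con:cluster} is
\[
\log|G|=\big(\lfloor w/2\rfloor+o(1)\big)N .
\]

\subsection{A Signature-Based Construction}

We now replace each stored sequence by a signature of $(1+o(1))\log M$ bits, in such a way that the signatures of two confusable sets differ by a $w$-pattern. We begin with the structure of confusable sets.

\begin{lemma}\label{lem:confusable}
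Let $\cS,\cT\in\cX$ be confusable. Then $|\cS\triangle\cT|\le2w$, and $\cS\triangle\cT$ is a union of at most $w$ sets of edit diameter at most $2\epsilon$. Every word of $\cT$ is within $2\epsilon$ edits of a word of $\cS$.
\end{lemma}

\begin{proof}
The channel maps both $\cS$ and $\cT$ onto the common output $\mathcal Y$, which gives the last statement. Each of $\cS\triangle\mathcal Y$ and $\cT\triangle\mathcal Y$ is covered by at most $t$ pairs, consisting of an erroneous sequence and its image. This proves the lemma when $w=2t$.

When $w=t$, the images of erroneous sequences are exactly the words of $\mathcal Y$ whose length is not $L$. There are at most $t$ of them. So $\cS$ and $\cT$ have the same error-free sequences, and we group their at most $2t$ erroneous sequences by image.
\end{proof}

The main part of the signature is a hash of the substrings of a sequence. Linear hashing of substring counts was used for deletion codes by En Gad \cite{EnG26}. Our hash is sparse, so that an edit changes few of its bits. Put
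\[
\ell=\lceil\log L\rceil,\qquad N_0=\lceil\log M+2L/\ell\rceil,\qquad\rho=8\epsilon\ell^6 .
\]
Given a map $u:\{0,1\}^L\to\{0,1\}^{N_0}$, call $\cS\in\cX$ \emph{spread} if every Hamming ball of radius $\rho$ contains $u(x)$ for fewer than $2\ell$ sequences $x\in\cS$.

\begin{lemma}\label{lem:label}
For large $L$ there is a map $u$ such that at least half of the sets in $\cX$ are spread, and $d_H(u(x),u(y))\le\rho$ whenever $x$ and $y$ are within $2\epsilon$ edits.
\end{lemma}

\begin{proof}
Note that $N_0\le L$. Let $k=\ell^2$, and let $\Sigma(x)$ be the set of contiguous substrings of $x$ of length $k$. For each $\kappa\in\{0,1\}^k$ choose $b_\kappa\in\F_2^{N_0}$ at random, all bits being independent and equal to $1$ with probability $\ell^4/L$. Put
\[
u(x)=\sum_{\kappa\in\Sigma(x)}b_\kappa .
\]
By the Chernoff bound, all $b_\kappa$ have weight at most $2\ell^4$ except with probability at most $2^ke^{-\ell^4/3}=o(1)$. One edit changes $\Sigma(x)$ in at most $2k$ elements, so this weight bound implies the distance property.

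Let $T=\lceil L/\ell^3\rceil$. In a tuple $(x_1,\dots,x_{2\ell})$, call $x_i$ \emph{fresh} if at least $T$ elements of $\Sigma(x_i)$ lie outside $\Sigma(x_1)\cup\dots\cup\Sigma(x_{i-1})$. A word that is not fresh is described by a list of $T$ substrings, a pointer for each of its $\lfloor L/k\rfloor$ disjoint windows of length $k$, and its last $k$ bits. Given the earlier words, the number of such words is at most
\[
2^{kT+k}(2\ell L+T)^{L/k}=2^{O(L/\ell)}.
\]
If $x_i$ is fresh, condition on the vectors $b_\kappa$ used by the earlier words. The bits of $u(x_i)$ are then independent with bias at most $(1-2\ell^4/L)^T\le L^{-2}$. So $u(x_i)$ takes any given value with probability at most $2^{1-N_0}$.

Fix a ball of radius $\rho$. Its volume is $V\le(L+1)^\rho$. A uniform $\cS\in\cX$ contains $2\ell$ given distinct words with probability at most $(M/2^L)^{2\ell}$. Sum over $x_{2\ell},\dots,x_1$ in this order. The expected number of tuples of distinct words of $\cS$ that $u$ maps into the ball is at most
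\[
\Big(\frac M{2^L}\Big)^{2\ell}\Big(2^{O(L/\ell)}+2^LV2^{1-N_0}\Big)^{2\ell}\le\big(2^{-L/\ell}\big)^{2\ell}=2^{-2L}.
\]
There are at most $2^L$ balls. Hence $\cS$ fails to be spread with probability at most $2^{-L}$ over the choice of $u$ and $\cS$. Markov's inequality gives a map with both properties.
\end{proof}

The map $u$ need not be injective on $\cS$. We resolve its collisions with a short tag, borrowing the idea of syndrome compression \cite{SGB20}. For a spread set $\cS$ and $x\in\cS$, let
\[
\mathcal N_\cS(x)=\{y\in\cS:d_H(u(x),u(y))\le\rho\}.
\]
Consider the words $x'\ne x$ of length $L$ that are within $2\epsilon$ edits of some member of $\mathcal N_\cS(x)$. There are $L^{O(1)}$ of them. Read words as integers, and let $\pi$ be the least prime that divides none of the differences $x-x'$. Each difference has at most $L$ prime factors, so $\pi\le L^{O(1)}$. The \emph{signature}
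\[
\sig_\cS(x)=\big(u(x),\ \pi,\ x\bmod\pi\big)
\]
is thus a binary word of a fixed length $N=N_0+O(\ell)=(1+o(1))\log M$. It depends only on $x$ and $\mathcal N_\cS(x)$.

\begin{construction}\label{con:sets}
Let $w\le4$, and let $h$ and $G$ be as in Construction~\ref{con:cluster}. For $a\in G$ define
\[
\cC(M,L,a)=\Big\{\cS\in\cX:\ \cS\text{ is spread},\ \sum_{x\in\cS}h(\sig_\cS(x))=a\Big\}.
\]
\end{construction}

\begin{lemma}\label{lem:sets}
For large $L$ and all $a$, the code $\cC(M,L,a)$ is a $(0,t,\epsilon)_{\mathsf T}$ error-correcting code.
\end{lemma}

\begin{proof}
Let $\cS,\cT$ be spread and confusable, possibly equal. Suppose that $\sig_\cS(x)=\sig_\cT(x')$. By Lemma~\ref{lem:confusable}, $x'$ is within $2\epsilon$ edits of some $y\in\cS$. Since $u(x')=u(x)$, we have $y\in\mathcal N_\cS(x)$. The congruence $x'\equiv x\pmod\pi$ then forces $x'=x$.

Consequently the signatures within a set are distinct. Moreover, if $\cS\ne\cT$, then the difference $\mu$ of the indicator functions of their signature sets is nonzero.

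The signature of a sequence $x$ can lie in the support of $\mu$ only if $x\in\cS\triangle\cT$ or $\mathcal N_\cS(x)\ne\mathcal N_\cT(x)$. In both cases $d_H(u(x),u(y))\le\rho$ for some $y\in\cS\triangle\cT$. Both sets are spread. By Lemmas~\ref{lem:confusable} and~\ref{lem:label}, the support therefore has at most $8w\ell$ elements and lies in $w$ balls of radius $2\rho+O(\ell)$. Both numbers are at most $P$ for large $L$. So $\mu$ is a $w$-pattern, and by Lemma~\ref{lem:cluster} the two sets have different check values.
\end{proof}

By the pigeonhole principle, some $a\in G$ satisfies
\begin{equation}\label{eq:upper}
r(\cC(M,L,a))\le\log|G|+1=\big(\lfloor w/2\rfloor+o(1)\big)\log M .
\end{equation}
The tables $(b_\kappa)$ and $(\omega_r)$ have size $M^{o(1)}$. Given them, a decoder can test all inputs consistent with its output in time polynomial in $M$.

\subsection{Constructions Based on Caps}

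We now prove Theorem~\ref{thm:caps}. Three distinct collinear points over $\F_p$ form an \emph{$\alpha$-triple}
\[
\big(x,\ y,\ (1-\alpha)x+\alpha y\big),\qquad x\ne y,
\]
for some $\alpha\in\F_p\setminus\{0,1\}$. We first avoid one value of $\alpha$ by lifting its triples to real lines. Lifting to the reals also underlies the nonlinear codes of \cite{Yek26}. Lemma~\ref{lem:super} then lets us avoid all $p-2$ values at once.

\begin{lemma}\label{lem:single}
For every $0<\delta<1/7$ there is a set of primes of positive density with the following property. For each $p$ in it, each $\alpha\in\F_p\setminus\{0,1\}$ and each $n$, some subset of $\F_p^n$ of size at least $p^{(1-2\delta)n}/(n+1)^p$ contains no $\alpha$-triple.
\end{lemma}

\begin{proof}
\emph{Real models.} For a real number $\theta$ and a finite set $A\subset\Z[\theta]$, put $A^*=(A-A)+\theta(A-A)$. Call $(\theta,A)$ a \emph{model} if $|A|\ge2$ and $|A|\ge|A^*|^{1-\delta}$.

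Choose integers $k,H\ge2$ with $H^k\ge(4H)^{(1-\delta)(k+1)}$. Let $\mathcal P$ be the set of nonzero integer polynomials of degree at most $k$ whose coefficients have absolute value less than $2H$. Let $\Theta$ be the finite set of their complex roots. We fix finitely many models.
\begin{itemize}
\item For one transcendental real $\theta_0$, take $A=\{\sum_{i<k}a_i\theta_0^i:0\le a_i<H\}$ with integers $a_i$. Then $|A|=H^k$. Every nonzero element of $A^*$ is the value at $\theta_0$ of a member of $\mathcal P$, and $|A^*|\le(4H)^{k+1}$.
\item For each real $\theta\in\Theta$, of degree $e$ over $\mathbb Q$, take $A=\{\sum_{i<e}a_i\theta^i:0\le a_i<H'\}$. Then $|A|=H'^e$ and $|A^*|=O_\theta(H'^e)$, because $\theta^e$ is a rational combination of lower powers. A large $H'$ gives a model.
\end{itemize}

\emph{Choice of primes.} The field $\mathbb Q(\Theta)$ is Galois over $\mathbb Q$. By the Chebotarev density theorem, a set of unramified primes $p$ of positive density have a prime ideal $\mathfrak p\mid p$ whose Frobenius automorphism is complex conjugation. After discarding finitely many of them we have the following.
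\begin{itemize}
\item $p>2H$, so that the elements of $\Theta$ are $\mathfrak p$-integral.
\item Reduction modulo $\mathfrak p$ is injective on $\Theta$, and annihilates no nonzero element of $A^*$ for any of the algebraic models.
\item $|A^*|\le p^\delta$ for all the models.
\end{itemize}

For each $\alpha\in\F_p$ there are now a model $(\theta,A)$ and a ring homomorphism $\varphi:\Z[\theta]\to\F_p$, with $\varphi(\theta)=\alpha$, that annihilates no nonzero element of $A^*$. If $\alpha$ is a root modulo $p$ of no member of $\mathcal P$, take $\theta=\theta_0$. Otherwise $\alpha$ is the reduction of some $\theta\in\Theta$. The complex conjugate of $\theta$ lies in $\Theta$ and reduces to $\alpha^p=\alpha$. So $\theta$ is real, and we let $\varphi$ be reduction modulo $\mathfrak p$. When $\alpha\notin\{0,1\}$, also $\theta\notin\{0,1\}$.

\emph{Lifting.} Let $s$ be maximal with $|A^*|^s\le p$. For uniform $\zeta_1,\dots,\zeta_s\in\F_p$, the map $\Phi(b)=\sum_i\varphi(b_i)\zeta_i$ vanishes at a given nonzero $b\in(A^*)^s$ with probability $1/p$. There are fewer than $p$ such $b$, so we can fix the $\zeta_i$ such that it vanishes at none. Then $\Phi$ identifies $A^s\subset\R^s$ with a set $Y\subseteq\F_p$, and
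\[
|Y|=|A|^s\ge(p/|A^*|)^{1-\delta}\ge p^{1-2\delta}.
\]
Suppose that $a,a',a''\in A^s$ satisfy $\Phi(a'')=(1-\alpha)\Phi(a)+\alpha\Phi(a')$. Then $\Phi$ vanishes at $(a''-a)+\theta(a-a')\in(A^*)^s$, so $a''=(1-\theta)a+\theta a'$.

Thus every $\alpha$-triple in $Y^n$ lifts to three distinct collinear points of $\R^{sn}$, and these cannot lie on a sphere. The norm of the lift of a word in $Y^n$ depends only on how often each letter occurs, so it takes at most $(n+1)^p$ values. The largest class of equal norm is the required set.
\end{proof}

Fix such a prime $p$ and a large $n$, and put $e=\lfloor3\delta n\rfloor$. If a subset of $\F_p^n$ has density $\tau$, then $\lceil\tau^{-1}n\ln p\rceil+1$ random translates of it cover $\F_p^n$ with positive probability. For the sets of Lemma~\ref{lem:single} this number is at most $p^e$. Translation preserves $\alpha$-triples. So for each $\alpha$ there is a coloring $\kappa_\alpha:\F_p^n\to\F_{p^e}$ with no monochromatic $\alpha$-triple. Put $g_\alpha=(\kappa_\alpha,\kappa_\alpha^2)$. Then
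\begin{equation}\label{eq:g}
(1-\alpha)g_\alpha(x)+\alpha g_\alpha(y)\ne g_\alpha\big((1-\alpha)x+\alpha y\big)\qquad\text{for all }x\ne y.
\end{equation}
Indeed, equality would give $\alpha(1-\alpha)(\kappa_\alpha(x)-\kappa_\alpha(y))^2=0$, and the triple would be monochromatic.

\begin{construction}\label{con:cap}
Let $K=\lceil\sqrt{m/n}\,\rceil$. Pad $x\in\F_p^m$ with zeros and cut it into blocks $x_j\in\F_p^n$, where $j\in\{0,\dots,K-1\}^2$. Define
\[
F(x)=\sum_{i=2}^{p-1}z^{v_i}\sum_jg_i(x_j)z^j ,
\]
and let $\mathcal K_m\subseteq\F_p^m$ be a largest fiber of $F$.
\end{construction}

\begin{lemma}\label{lem:cap}
The set $\mathcal K_m$ is a cap, and $|\mathcal K_m|\ge p^{(1-7\delta)m}$ for all large $m$.
\end{lemma}

\begin{proof}
The polynomial $F(x)$ consists of at most $2e(K+p^2)^2\le7\delta m$ symbols of $\F_p$, which gives the size.

Suppose that $(x,y,y')$ is an $\alpha$-triple in $\mathcal K_m$. Put
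\[
\sigma_i(j)=(1-\alpha)g_i(x_j)+\alpha g_i(y_j)-g_i(y'_j).
\]
Since $F$ is constant on the triple, $\sum_iz^{v_i}\sigma_i=0$. If $x_j=y_j$, then also $y'_j=x_j$, and every $\sigma_i(j)$ vanishes. If $x_j\ne y_j$, then $\sigma_\alpha(j)\ne0$ by \eqref{eq:g}. The second case occurs because $x\ne y$. This contradicts Lemma~\ref{lem:super}.
\end{proof}

We turn these caps into codes by identifying $\F_p^m$ with $\F_{p^m}$ and using $\mathcal K_m$ as the set of locators. This follows the plan of \cite{Dum95,YD04}, with the cap taking the place of the norm checks that exclude collinear locators there.

\begin{construction}\label{con:linear}
Let $4\le d\le p+2$, and let $m>(d-3)!$ be prime. Define $\mathcal B_d$ to be the $\F_p$-linear code with parity-check columns
\[
(1,x,x^2,\dots,x^{d-3}),\qquad x\in\mathcal K_m .
\]
For $m=2k$, define $\mathcal B'$ to be the $\F_p$-linear code with parity-check columns
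\[
\big(1,\ x,\ x^{1+p^k},\ x^{1+p^{k+1}}\big),\qquad x\in\mathcal K_m .
\]
\end{construction}

\begin{lemma}\label{lem:linear}
The code $\mathcal B_d$ has distance at least $d$, and $\mathcal B'$ has distance at least $6$.
\end{lemma}

\begin{proof}
By the Vandermonde determinant, $\mathcal B_d$ has distance at least $d-1$. Yekhanin and Dumer \cite[Thm.~4]{YD04} proved the following for $p>d-3$ and prime $m>(d-3)!$: if a word over $\F_p$ of weight $d-1$ satisfies the checks $1,x,\dots,x^{d-3}$ over $\F_{p^m}$, then its locators lie on an affine line over $\F_p$. A cap contains no such locators.

Now let $(b_1,\dots,b_s)$ be the nonzero entries of a nonzero word of $\mathcal B'$, with locators $x_1,\dots,x_s$. The first two checks give $s\ge3$. Equip $\F_{p^m}^s$ with the nondegenerate bilinear form $\sum_ib_iy_iy'_i$. Write $\mathbf x_r=(x_i^{p^r})_{i\le s}$, and let
\[
U=\operatorname{span}(\mathbf 1,\mathbf x_0,\mathbf x_1),\qquad U'=\operatorname{span}(\mathbf 1,\mathbf x_k,\mathbf x_{k+1}).
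\]
The checks and their Frobenius powers show that $U\perp U'$. For the product of $\mathbf x_1$ and $\mathbf x_k$, use $(x^{1+p^{k+1}})^{p^k}=x^{p^k+p}$.

The points $x_1,x_2,x_3$ are not collinear, so $(x_3-x_1)/(x_2-x_1)\notin\F_p$. Hence
\[
(x_2-x_1)(x_3-x_1)^p-(x_3-x_1)(x_2-x_1)^p\ne0,
\]
which gives $\dim U=3$. Applying a power of the Frobenius map gives $\dim U'=3$. Therefore $s\ge\dim U+\dim U'=6$.
\end{proof}

Take $\delta=\eta/7$. Then $\mathcal K_m$ is a cap of size at least $p^{(1-\eta)m}$, and both codes have length $|\mathcal K_m|$. The code $\mathcal B_d$ has at most $1+(d-3)m$ check symbols. The code $\mathcal B'$ has at most $1+5m/2$, because $x^{1+p^k}\in\F_{p^k}$. This gives the bounds on $\clin$.

Finally, $c(q,d)\le c(p,d)$ for $q\le p$ by a lemma of Gevorkyan \cite[Lemma~2]{YD04}. Letting $\eta\to0$ yields $c(q,6)\le5/2$ and completes the proof of Theorem~\ref{thm:caps}.

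\section{Upper Bounds}\label{sec:bounds}

It remains to bound the size of codes over sets. For types $\mathcal H$ and $\mathcal D$ the bounds we need appear in \cite{LSWY20,WS22}. The following argument covers all four types and shows how the classical problem is contained in ours. It holds for every $t$, with $w$ as in \eqref{eq:w}.

\begin{thm}\label{thm:bound}
Let $1\le b\le\epsilon$ be an integer, with $2b\le\epsilon$ in the case that $\mathsf T=\mathcal L$ and $\epsilon\ge2$. Put $q=2^b$ and $n=\lceil M/2\rceil$. For large $L$, every $(0,t,\epsilon)_{\mathsf T}$ error-correcting code $\cC\subseteq\cX$ satisfies
\[
\frac{|\cC|}{|\cX|}\le\frac{A_q(n,w+1)}{q^n}+2^{-M}.
\]
\end{thm}

\begin{proof}
Divide $\{0,1\}^L$ into cells of $q$ words that agree outside the last $b$ positions. Call two sets equivalent if the same cells contain exactly one of their sequences and the sets agree on all other cells. A class with $n'$ singly occupied cells is a copy of the $q$-ary Hamming space of length $n'$.

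Two members of a class at distance at most $w$ are confusable. If $w=2t$, rewrite the last $b$ bits of at most $t$ sequences in each. If $w=t$, delete the last $b$ bits of the sequences in which they differ. The ratio $A_q(n',w+1)/q^{n'}$ does not increase with $n'$. So $\cC$ occupies at most a fraction $A_q(n,w+1)/q^n$ of every class with $n'\ge n$.

To bound the remaining classes, draw the sequences of a uniform set one at a time. If $n'<n$, then more than $M/4$ draws land in a cell that is already occupied. Given the past, each draw does so with probability at most $qM/(2^L-M)=o(1)$. Hence $n'<n$ has probability at most $2^M(o(1))^{M/4}\le2^{-M}$.
\end{proof}

Together with the Hamming bound, Theorem~\ref{thm:bound} gives
\[
r(\cC)\ge\big(c(2^b,w+1)-o(1)\big)\log M\ge\big(\lfloor w/2\rfloor-o(1)\big)\log M .
\]
For $w\le4$ this matches \eqref{eq:upper} and completes the proof of Theorem~\ref{thm:sets}. For $w\ge5$, codes over sets that meet the right-hand side for every $\epsilon$ would give $c(q,w+1)=\lfloor w/2\rfloor$ for every $q$, which remains open.

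\end{document}
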